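\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\numberwithin{equation}{section}

\begin{document}

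\title[A sharp Masur criterion for WP rays]{A sharp Masur criterion for Weil-Petersson geodesic rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how slowly a Weil-Petersson geodesic ray with non-uniquely ergodic ending lamination can degenerate. On every surface of complexity at least four we construct recurrent rays of this kind that have at most one short curve at each time $t$, of length at least a constant times $(\log t)^{-2}$. Conversely, if the product of the lengths of the short curves is at least $(\log t)^{-a}$ for some $a<2$, then the ending lamination is uniquely ergodic. In complexities two and three the transition occurs at a polynomial rate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A geodesic ray in Teichm\"uller space, for either the Teichm\"uller or the Weil-Petersson (WP) metric, determines a lamination on the surface. One would like to read the ergodic properties of this lamination from the excursions of the ray in moduli space. For the Teichm\"uller metric the basic result is Masur's criterion \cite{Ma}: a \emph{recurrent} ray, one that returns to a compact subset of moduli space at arbitrarily large times, has uniquely ergodic vertical foliation. Cheung and Eskin \cite{CE}, Trevi\~no \cite{Tre} and Smith \cite{Sm} showed that slow divergence is enough; see also \cite{CT}.

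For the WP metric, Brock, Masur and Minsky \cite{BMM1} defined the ending lamination of a ray and proved that it is minimal and filling when the ray is recurrent. If the ray stays in a compact subset of moduli space, the lamination is also uniquely ergodic \cite{BMM2,Ha}. Brock and Modami \cite{BM} discovered that recurrence does not suffice. Using laminations of Leininger, Lenzhen and Rafi \cite{LLR}, they found recurrent WP rays with non-uniquely ergodic ending lamination on the five-punctured sphere and on closed surfaces. Brock, Leininger, Modami and Rafi extended the construction to obtain the maximal number of ergodic measures \cite{BLMR1}, and WP rays whose limit set in the Thurston boundary is a circle \cite{BLMR2}. In all of these examples the amount of twisting in the $k$-th excursion grows at least exponentially with $k$.

This leaves a wide gap between bounded rays and the known counterexamples. In this paper we locate the transition. Let $S=S_{g,n}$ have complexity $\xi=3g-3+n\ge2$. For $X\in\Teich(S)$ let $\sys(X)$ be the length of the shortest closed geodesic, and let
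$$\Pi(X)=\prod_\gamma\min\{1,\ell_\gamma(X)\},$$
where $\gamma$ ranges over the simple closed geodesics. At most $\xi$ factors differ from $1$, so $\min\{1,\sys\}^\xi\le\Pi\le\sys$. All rays are infinite and have unit speed.

\begin{thm}\label{thm:examples}
Suppose that $\xi\ge4$. There are a WP geodesic ray $r$ with minimal, filling, non-uniquely ergodic ending lamination, and constants $\epsilon,C>0$, such that for every $t\ge2$:
\begin{enumerate}
\item $\sys(r(s))\ge\epsilon$ for some $s\in[t,t+C\log t]$;
\item at most one simple closed geodesic of $r(t)$ is shorter than $\epsilon$, and
$$\sys(r(t))\ge\Pi(r(t))\ge\frac1{C(\log t)^2}.$$
\end{enumerate}
\end{thm}

The exponent $2$ in the bound for $\Pi$ is optimal, by the following substitute for Masur's criterion. It does not assume recurrence.

\begin{thm}\label{thm:criterion}
Let $r$ be a WP geodesic ray such that
$$\Pi(r(t))\ge\frac{(\log\log t)^{4\xi+1}}{(\log t)^2}$$
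for all large $t$. Then the ending lamination of $r$ is minimal, filling and uniquely ergodic.
\end{thm}

The hypothesis $\xi\ge4$ in Theorem \ref{thm:examples} is optimal as well.

\begin{thm}\label{thm:low}
Suppose that $\xi\in\{2,3\}$. There are constants $0<\theta_1<\theta_2$ with the following properties.
\begin{enumerate}
\item Every WP ray with $\sys(r(t))\ge t^{-\theta_1}$ for all large $t$ has minimal, filling, uniquely ergodic ending lamination.
\item There is a recurrent WP ray with minimal, filling, non-uniquely ergodic ending lamination and with $\sys(r(t))\ge t^{-\theta_2}$ for all large $t$.
\end{enumerate}
\end{thm}

\begin{remark}
For $\xi\ge4$ and $a>0$, Theorems \ref{thm:examples} and \ref{thm:criterion} say that the condition $\liminf_{t\to\infty}(\log t)^a\,\Pi(r(t))>0$ forces unique ergodicity if and only if $a<2$. The same holds for the systole among rays with one short curve at a time. For the systole of an arbitrary ray we only obtain that the critical exponent lies in $[2/\xi,2]$. We do not determine it, nor the best exponents in Theorem \ref{thm:low}.
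\end{remark}

The examples are built in \S\ref{sec:lam} and \S\ref{sec:rec} from partial pseudo-Anosov maps, an idea used for the Thurston metric by Telpukhovskiy \cite{Te}. We control the ray by a bottleneck argument, in the spirit of Minsky and Modami \cite{MiMo}. The criterion is proved in \S\ref{sec:ue}. Its main step shows that no curve stays short for much longer than $\Pi^{-1/2}$. We then use convexity of length functions as a flaring condition (compare \cite{BFe,BMM2}) to bound the flat systole of an associated Teichm\"uller ray, and finish with a variant of the arguments of \cite{CE,Tre,Sm}.

\section{Background}

\begin{notation}
A \emph{curve} is the isotopy class of an essential, non-peripheral simple closed curve. The letters $C,c$ denote positive constants that may change from line to line. They depend only on $S$, on their subscripts and, in \S\ref{sec:lam} and \S\ref{sec:rec}, on the objects fixed there. We write $d$ for the WP distance. Along a WP geodesic, $\ell_\gamma(t)$ is the length of $\gamma$ at time $t$, and primes denote derivatives in $t$. A surface is \emph{$\epsilon$-thick} if its systole is at least $\epsilon$.
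\end{notation}

\subsection{Curves and subsurfaces}

Every hyperbolic structure on $S$ has a \emph{Bers pants decomposition}, whose curves (\emph{Bers curves}) have length bounded in terms of $S$. More generally, a multicurve of bounded length extends to a pants decomposition of bounded length \cite[Chapter 5]{Bu}. Adding shortest transversals to a Bers pants decomposition gives a \emph{Bers marking}.

\head{Subsurface coefficients:} For a subsurface $Y$, let $d_Y(\cdot,\cdot)$ be the diameter of the union of the projections to the curve complex $\mathcal C(Y)$ \cite{MM2}. A hyperbolic structure is projected by means of a Bers marking. We write $d_\gamma$ if $Y$ is an annulus about $\gamma$. A pseudo-Anosov map of $Y$ has positive translation length on $\mathcal C(Y)$ \cite{MM1}.

The annular cover of $X$ corresponding to $\gamma$ is the cylinder
\begin{equation}\label{eq:cyl}
\{z=x+iy:0<y<H\}/\mathbb Z,\qquad H=\pi/\ell_\gamma(X),
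\end{equation}
with metric $\ell_\gamma|dz|/\sin(\ell_\gamma y)$. The \emph{twist} of a geodesic crossing this cylinder is the horizontal displacement between its endpoints. Equivalently, it is the signed length of its orthogonal projection to $\gamma$, divided by $\ell_\gamma$. Up to a bounded error, $d_\gamma(\alpha,\beta)$ is the absolute difference of the twists of lifts of $\alpha$ and $\beta$ \cite[\S3]{Mi}.

\head{Penner's construction:} Let $\Gamma$ be a union of two multicurves that fills $S$, and let $\Omega$ be its intersection matrix. Let $\cD_\gamma$ be the positive Dehn twist if $\gamma$ is in the first multicurve, and the negative twist if it is in the second. Penner \cite{Pe} showed that if a subset of $\Gamma$ fills a subsurface $Y$, then any product of the corresponding $\cD_\gamma$ in which each one occurs is pseudo-Anosov on $Y$. Smoothing $\Gamma$ to a bigon track, he also showed that the twists act linearly on weights $v\in\mathbb R_{\ge0}^\Gamma$, by $\cD_\gamma v=v+(\Omega v)_\gamma\,\gamma$. If a positive word $F$ in the twists has matrix $M$, then
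\begin{equation}\label{eq:penner}
i(F(\beta),\gamma)=(\Omega M\beta)_\gamma\qquad(\beta,\gamma\in\Gamma),
\end{equation}
as one sees by applying $\cD_\gamma^n$, dividing by $n$ and letting $n\to\infty$.

\subsection{The Weil-Petersson metric}

We refer to \cite{W1,W2} for the following facts. The WP metric is K\"ahler, negatively curved and geodesically convex, and its completion $\overline{\Teich(S)}$ is $\CAT(0)$. For a multicurve $\sigma$, the closed stratum $\cS(\sigma)$ on which $\sigma$ is pinched is convex, and is the product of the completed Teichm\"uller spaces of the components of $S\setminus\sigma$. We have $d(X,\cS(\sigma))^2\le2\pi\sum_{\gamma\in\sigma}\ell_\gamma(X)$, and $\ell_\gamma^{1/2}$ has bounded gradient where $\ell_\gamma$ is bounded. A pseudo-Anosov map has an axis, and balls disjoint from the axis have uniformly bounded nearest point projections to it \cite[Proposition 8.1]{BF}.

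\head{Quasi-isometric model:} Brock's quasi-isometry with the pants graph \cite{Br} and the hierarchy paths of \cite{MM2} give the following, for a non-annular subsurface $Y$ and $X,X'\in\overline{\Teich(S)}$.
\begin{enumerate}
\item[(H1)] $d_Y(X,X')\le Cd(X,X')+C$. In particular, if $\gamma$ has non-empty projection to $Y$, then $d_Y(X,\gamma)\le Cd(X,\cS(\gamma))+C$.
\item[(H2)] If $d_Y(X,X')\ge C$, then $d(X,\cS(\partial Y))\le Cd(X,X')+C$.
\item[(H3)] $X$ and $X'$ are joined by a uniform quasi-geodesic on which $d_Y(X,\cdot)\le d_Y(X,X')+C$.
\end{enumerate}

\head{Segments of bounded length:} The first two parts of the next lemma are Modami's \cite[Corollaries 4.10 and 4.11]{Mo}. The third follows from the Geodesic Limit Theorem \cite[\S4]{Mo}, as in the proof of \cite[Lemma 4.2]{BM}: a limit of segments of length $T$ either meets $\Teich(S)$, or has a curve pinched throughout.

\begin{lem}\label{lem:modami}
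Let $\zeta$ be a WP segment of length at most $T$ with endpoints $X,X'\in\Teich(S)$, and let $\gamma$ be a curve.
\begin{enumerate}
\item If $\ell_\gamma\ge\epsilon$ on $\zeta$, then $d_\gamma(X,X')\le C_{T,\epsilon}$.
\item If $X$ and $X'$ are at distance at least $1$ from $\cS(\gamma)$ and $d_\gamma(X,X')\le n$, then $\ell_\gamma\ge c_{T,n}$ on $\zeta$.
\item If $\zeta$ has length $T$ and no curve has length at most $1$ on all of $\zeta$, then $\zeta$ contains a $c_T$-thick point.
\end{enumerate}
\end{lem}

\head{Length functions:} Consider a WP geodesic tangent at $X$ to a harmonic Beltrami differential $\mu$ of norm one. We use two estimates of Wolpert \cite{W2}, restated in \cite[\S3]{W3}. For every closed geodesic $\gamma$, simple or not, with axis $\tilde\gamma$,
\begin{equation}\label{eq:hess}
\ell_\gamma''\ge c\int_{\mathbb H^2/\langle\gamma\rangle}e^{-2\operatorname{dist}(z,\tilde\gamma)}|\mu(z)|^2\,dA.
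\end{equation}
In particular length functions are strictly convex. If $\gamma$ is a curve with $\ell_\gamma\le1$, and $\rho=\ell_\gamma^{1/2}$, $\Lambda=\grad\rho$, then
\begin{equation}\label{eq:conn}
\nabla_U\Lambda=3\rho^{-1}\langle J\Lambda,U\rangle J\Lambda+O(\rho^3\|U\|),
\end{equation}
where $J$ is the complex structure.

\begin{lem}\label{lem:pointwise}
Let $u_R(p)$ be the supremum of $|\mu|+|\nabla\mu|$ on the ball of radius $R$ about $p\in X$.
\begin{enumerate}
\item $\int_\gamma u_R^2\,ds\le Ce^{3R}\ell_\gamma''$ for every closed geodesic $\gamma$.
\item If $p$ lies on a loop of length at most $L$ that is freely homotopic to a curve $\gamma$, then $|\mu(p)|\le C_L\sqrt{\ell_\gamma''}/\ell_\gamma$.
\item $|\mu|\le C$ on the standard cusp neighborhoods. Moreover
$$\|\mu\|_\infty\le C\sys(X)^{-1/2}\quad\text{and}\quad\|\mu\|_\infty\le C+C\sum_{\ell_\gamma\le1}\sqrt{\ell_\gamma''/\ell_\gamma}.$$
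\end{enumerate}
\end{lem}

\begin{proof}
In $\mathbb H^2$ we have the mean value inequality $u_R(p)^2\le C\int_{B(p,R+1)}|\mu|^2$. Integrating it along $\gamma$ and applying \eqref{eq:hess} gives (1).

In (2), the lift of $p$ to the annular cover is at a distance $x$ from the closed geodesic with $e^x\le C_L/\ell_\gamma$. A unit ball of $\mathbb H^2$ about it projects to this cover with multiplicity at most $1+C/(\ell_\gamma e^x)$. Hence $|\mu(p)|^2\le C(e^{2x}+e^x/\ell_\gamma)\ell_\gamma''\le C_L\ell_\gamma''/\ell_\gamma^2$.

For (3), note that $|\mu|\le C$ wherever the injectivity radius is bounded below. If $\ell=\ell_\gamma\le1$, then in the coordinates \eqref{eq:cyl} we have $|\mu|=|\varphi|\sin^2(\ell y)/\ell^2$, where $\varphi$ is holomorphic and bounded on the circles $y=1$ and $y=H-1$. Between these circles $\varphi$ differs from its constant Fourier coefficient $\varphi_0$ by at most $Ce^{-2\pi\min\{y,H-y\}}$. So there $|\mu|\le C+|\varphi_0|/\ell^2$. The last term is at most the mean of $|\mu|$ on $\gamma$. This mean is at most $C\sqrt{\ell''/\ell}$ by (1), and at most $C\ell^{-1/2}$ by the mean value inequality. In a cusp the same argument applies with $\varphi_0=0$.
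\end{proof}

\head{Ending laminations:} An \emph{ending measure} of a ray is a projective limit of distinct Bers curves of points on the ray. The supports of the ending measures, together with the curves whose length tends to zero, form a lamination, the \emph{ending lamination}. For a recurrent ray it is minimal and filling \cite{BMM1}.

\section{Non-uniquely ergodic laminations}\label{sec:lam}

Assume $\xi\ge4$. Then there are disjoint, non-isotopic separating curves $\alpha_0,\alpha_1$ that cut off disjoint subsurfaces $A_0,A_1$, each a one-holed torus or a disk with three punctures. Let $B_k$ be the complement of $A_k$. Here, and for the objects $a_k,b_k,e_k,\phi_k,\psi_k,\cA_k,\cB_k$ below, the index is read modulo $2$. Note that $A_{k+1}\subset B_k$.

Choose curves $a_k,b_k$ filling $A_k$. Choose a curve $e_k\subset B_k$, disjoint from $a_{k+1}$, such that $a_{k+1},b_{k+1},e_k$ fill $B_k$. Any curve of $B_k\setminus a_{k+1}$ far from the projection of $b_{k+1}$ will do, and it meets $b_{k+1}$. Apply Penner's construction to the multicurves $\{b_0,a_1,e_0\}$ and $\{a_0,b_1,e_1\}$. For an integer $N\ge2$ put
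$$\phi_k=\cD_{a_{k+1}}\cD_{b_{k+1}}\cD_{e_k},\qquad\psi_k=\cD_{a_k}^N\cD_{b_k}^N.$$
These maps commute, and are pseudo-Anosov on $B_k$ and on $A_k$ respectively. We use the same letters for their matrices. Put $\cA_k=\{a_k,b_k\}$ and $\cB_k=\cA_{k+1}\cup\{e_k\}$, so that $\Gamma=\cA_k\sqcup\cB_k\sqcup\{e_{k+1}\}$.

Let $n_k=\lceil\log k\rceil$. Given $k_0\ge2$ and positive integers $p_k$, define
$$F_{k_0}=\mathrm{id},\qquad F_{k+1}=F_k\,\phi_k^{n_k}\psi_k^{p_k}.$$
Give $\mathbb R^\Gamma$ the $\ell^1$ norm $|\cdot|$. Fix $\kappa\ge2$, independent of $N$, with $\|\phi_k^{n_k}\|\le k^\kappa$ for all $k\ge2$.

\begin{prop}\label{prop:lam}
For all large $k_0$ the integers $p_k$ can be chosen so that:
\begin{enumerate}
\item $c_N\log k\le p_k\le4\kappa\log k/\log N+C_N$, with constants independent of $k_0$;
\item the sequences $F_k(a_k)$ and $F_k(a_{k+1})$, where $k\equiv k_0\pmod2$, have no common accumulation point in $\mathcal{PML}(S)$.
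\end{enumerate}
\end{prop}

\begin{proof}
Let $M_k$ be the matrix of $F_k$, and put $s_k=\|M_k\|$ and $z_k(p)=|M_k\psi_k^p(a_k+b_k)|$. Coordinatewise we have
\begin{gather*}
N(a_k+b_k)\le\psi_k(a_k+b_k)\le C_N(a_k+b_k),\\
a_k+b_k\le\psi_ke_{k+1}-e_{k+1}\le C_N(a_k+b_k).
\end{gather*}
In particular $Nz_k(p)\le z_k(p+1)\le C_Nz_k(p)$. Let $p_k$ be the least positive integer with $z_k(p_k-1)\ge k^{2\kappa}s_k$. Since $z_k(0)\le2s_k$, we get $z_k(p_k)\le C_Nk^{2\kappa}s_k$. Write
\begin{equation}\label{eq:column}
M_{k+1}e_{k+1}=M_k\phi_k^{n_k}e_{k+1}+w_k,\qquad w_k=\sum_{j<p_k}M_k\psi_k^j(\psi_ke_{k+1}-e_{k+1}).
\end{equation}
The first term has norm at most $k^\kappa s_k$. The vector $w_k$ lies in the cone spanned by $M_k\cA_k$, and $k^{2\kappa}s_k\le|w_k|\le C_Nz_k(p_k)$.

The columns of $M_{k+1}$ indexed by $\cA_k$ have norm at most $z_k(p_k)$, and those indexed by $\cB_k$ at most $k^\kappa s_k$. Hence $s_{k+1}\le C_Nz_k(p_k)\le C_Nk^{2\kappa}s_k$. The matrices $M_k$ increase with $k$, so $z_{k+2}(0)\ge z_k(p_k)\ge s_{k+1}/C_N$. It follows that $s_k\le C_Nk^{2\kappa}z_k(0)$ for all $k\ge k_0$, the first two cases being immediate. Therefore
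$$k^{2\kappa}/2\le z_k(p_k)/z_k(0)\le C_Nk^{4\kappa},$$
which gives (1).

Let $\Delta_k^A$ and $\Delta_k^B$ be the convex sets of unit vectors in the cones spanned by $M_k\cA_k$ and $M_k\cB_k$. Then $\Delta_{k+1}^A\subset\Delta_k^B$, and by \eqref{eq:column} the set $\Delta_{k+1}^B$ lies in the $2k^{-2}$-neighborhood of $\Delta_k^A$. So for $k\equiv k_0$ the sets $\Delta_k^A$ and $\Delta_k^B$ lie within $4/k_0$ of the faces of the standard simplex spanned by $\cA_{k_0}$ and $\cB_{k_0}$ respectively.

The map $v\mapsto[\Omega v]$ from the simplex to projective space is continuous. It takes these two faces to disjoint compact sets, because the coordinates of $\Omega v$ indexed by $\cB_{k_0}$ all vanish on the first face and never all vanish on the second. For large $k_0$ the closed $4/k_0$-neighborhoods of the faces also have disjoint images. By \eqref{eq:penner} and continuity of intersection numbers, this proves (2).
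\end{proof}

In the next section we show that all of these accumulation points are supported on the ending lamination of a single recurrent ray.

\section{Recurrence of geodesics}\label{sec:rec}

Fix $X_*\in\Teich(S)$. When $N$ is large, $\psi_k$ stretches curves much more than $\phi_k$ does, but it moves $X_*$ by a distance bounded independently of $N$. So the direction of the ray is governed by the maps $\phi_k$. We first show that passing from one of them to the other forces a visit to the thick part.

\begin{lem}\label{lem:bottleneck}
There are $D,\epsilon_0>0$ such that for each $k$ and all large $n$ the geodesic $\zeta_n=[\phi_{k-1}^{-n}X_*,\phi_k^nX_*]$ contains an $\epsilon_0$-thick point within distance $D$ of $X_*$.
\end{lem}

\begin{proof}
Write $\alpha,A,B,\phi$ for the objects with index $k-1$, and $\alpha',A',B',\phi'$ for those with index $k$. We first show that $D_n=d(X_*,\zeta_n)$ is bounded.

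Suppose that $D_n\to\infty$ along a subsequence. Let $(\cX,o)$ be an ultralimit of $(\overline{\Teich(S)},d/D_n,X_*)$ along it. This is a $\CAT(0)$ space. The strata $\cS(\alpha)$ and $\cS(\alpha')$ converge to closed convex subsets $\cP=\cX_A\times\cX_B$ and $\cP'=\cX_{A'}\times\cX_{B'}$. The negative half of the axis of $\phi$ converges to a ray $\varrho$ from $o$ in the factor $\cX_B$. The positive half of the axis of $\phi'$ converges to a ray $\varrho'$ in $\cX_{B'}$.

Let $h$ be the limit of $d_B(X_*,\cdot)/D_n$. By (H1), $h$ is Lipschitz and vanishes on $\cP'$. By (H2), it is locally constant outside $\cP$. On $\cP$ it depends only on the second coordinate, and it grows linearly in both directions along the limit axis. In $\cX_B$, nearest point projection to the limit axis is locally constant off the axis. Every point of $\cX_B$ with $h=0$ projects to $o$: by (H3) it is joined to $o$ by a path on which $h=0$, and such a path meets the axis only at $o$. Define $h'$ in the same way from $B'$.

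Let $\zeta$ be either a geodesic from $\varrho(a)$ to $\varrho'(a')$ with $a,a'>0$, or a geodesic line whose ends stay at bounded distance from $\varrho$ and $\varrho'$. In the second case $h$ tends to infinity at the initial end, so $\zeta$ meets $\cP$ at arbitrarily early times. Likewise it meets $\cP'$ at arbitrarily late times. Thus in both cases $h\circ\zeta$ has a first zero $\tau$. As $h$ is not locally constant at $\zeta(\tau)$, this point lies in $\cP$. By convexity $\zeta(t)\in\cP$ for all $t\le\tau$.

The $\cX_B$-coordinate of this part of $\zeta$ is a constant speed geodesic. Its projection to the axis changes only while it is on the axis, and ends at $o$. So it runs along $\varrho$, and reaches $o$ at time $\tau$. The symmetric statement holds after the last zero $\tau'$ of $h'\circ\zeta$. We have $\tau\le\tau'$, because $h'$ vanishes on $\cP$.

In the first case it follows that $\zeta$ has length at least $a+a'$, and hence passes through $o$. In particular $\varrho\cup\varrho'$ is a geodesic line. In the second case $\zeta$ is parallel to this line, so nearest point projection from $\zeta$ to it is injective, by the Flat Strip Theorem \cite[II.2.13]{BH}. Both $\zeta(\tau)$ and $\zeta(\tau')$ project to $o$, so $\tau=\tau'$. Then $\zeta(\tau)$ lies in both $\cX_A\times\{o\}$ and $\cX_{A'}\times\{o\}$. These are distinct factors of the limit of $\cS(\alpha\cup\alpha')$, so again $\zeta(\tau)=o$. But the limit of the $\zeta_n$ is a geodesic of one of these two kinds at distance $1$ from $o$. This contradiction shows that $D_n$ is bounded.

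Parametrize $\zeta_n$ so that $\zeta_n(0)$ is nearest to $X_*$. By convexity of the metric, its two halves stay at bounded distance from the orbits of $X_*$ under $\phi$ and $\phi'$. So for each $T$ and all large $n$, both $d_B(\zeta_n(-T),\zeta_n(0))$ and $d_{B'}(\zeta_n(0),\zeta_n(T))$ are at least $cT-C$. Every curve has non-empty projection to $B$ or to $B'$. Hence, by (H1), for a fixed large $T$ no curve has length at most $1$ on all of $\zeta_n([-T,T])$. Now apply Lemma \ref{lem:modami}(3).
\end{proof}

Choose $\delta>0$ so that the closed $\delta$-ball about any $\epsilon_0$-thick point is compact and $\epsilon_0/2$-thick. The next lemma is a form of the ruled triangle argument of \cite{BMM1}.

\begin{lem}\label{lem:angle}
There is $\vartheta\in(0,\pi/4)$ such that if $X$ is $\epsilon_0$-thick and $\angle_X(X',X'')>\pi-\vartheta$, then $[X',X'']$ passes within $\delta$ of $X$.
\end{lem}

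\begin{proof}
Suppose that it does not, and choose $W\in[X',X'']$ with $\angle_X(X',W)=\pi/2$. The curvature on the $\delta$-ball about $X$ has a uniform negative upper bound. So the Euclidean comparison angle $\bar\angle_X(X',W)$ is at least $\pi/2+\vartheta$, for a uniform $\vartheta>0$. By Alexandrov's lemma \cite[I.2.16]{BH}, $\bar\angle_X(X',W)+\bar\angle_X(W,X'')\le\pi$. Hence $\angle_X(X',X'')\le\pi/2+\bar\angle_X(W,X'')\le\pi-\vartheta$.
\end{proof}

Next we bound the depth of an excursion by its duration and its twisting. The differential equations in the proof were also exploited in \cite{W3,BMW}.

\begin{lem}\label{lem:depth}
Let $\epsilon\le1$. Let $[X,X']$ be a WP segment of length $T$ along which $\gamma$ is a shortest curve, with $\ell_\gamma(X)=\ell_\gamma(X')=\epsilon$. Then on this segment
$$1/\ell_\gamma\le C_\epsilon\big(T^2+d_\gamma(X,X')+1\big).$$
\end{lem}

\begin{proof}
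Let $U$ be the unit tangent of the segment and $\mu$ its harmonic Beltrami differential. With the notation of \eqref{eq:conn}, put $a=\langle\Lambda,U\rangle=\rho'$ and $b=\langle J\Lambda,U\rangle$. Fix a lift of a curve that crosses the cylinder \eqref{eq:cyl}, and let $\tw$ be its twist. We claim that
\begin{equation}\label{eq:twist}
\tw'=2\pi b/\rho^3+O(1/\rho).
\end{equation}

Lift $\mu$ to the cylinder. Let $V$ be a periodic vector field with $\bar\partial V=\mu$ whose imaginary part is zero on $y=0$ and constant on $y=H$. This constant is $H'$, and $\tw'$ is the difference of the values of $\re V$ at the two endpoints of the lift. Write $\mu=\mu_0(y)+\mu_1$, where $\mu_1$ has mean zero on every horizontal circle. We can take $V=V_0+V_1$, where $V_0(y)=-2i\int_0^y\mu_0$ and $V_1$ is obtained as follows. Extend $\mu_1$ to $\mathbb C/\mathbb Z$ by repeated reflection, and convolve it with $\cot\pi z+i\sgn y$. Because of the zero means, $\bar\partial V_1=\mu_1$, and by symmetry $V_1$ is real on both boundary circles. The kernel is integrable, so $|V_1|\le C\|\mu\|_\infty\le C/\rho$. Thus $dH(U)=\im V_0(H)$, and replacing $\mu$ by $i\mu$ gives $dH(JU)=\re V_0(H)$. Hence $\tw'=dH(JU)+O(1/\rho)$. This is \eqref{eq:twist}, as $H=\pi/\rho^2$.

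By \eqref{eq:conn}, $a'=3b^2/\rho+O(\rho^3)$ and $b'=-3ab/\rho+O(\rho^3)$. Therefore
\begin{equation}\label{eq:ode}
\big(\sqrt{a^2+b^2}\big)'=O(\rho^3),\qquad(\rho^3b)'=O(\rho^6).
\end{equation}
Let the minimum $\rho_0$ of $\rho$ occur at time $0$, and put $b_0=b(0)$. We may assume that $2\rho_0\le\sqrt\epsilon$. Let $\tau\in(0,T]$ be the time at which $\rho=2\rho_0$. As $a(0)=0$, the first equation gives $\rho_0\le|b_0|\tau+C\rho_0^3\tau^2$. So either $\rho_0^{-2}\le CT^2$, and we are done, or $|b_0|\tau\ge\rho_0/2$.

Since $\rho$ increases with $|t|$, the second equation in \eqref{eq:ode} gives $b/\rho^3=\rho_0^3b_0/\rho^6+O(T)$. In the remaining case, integration of \eqref{eq:twist} therefore yields
$$|\tw(X')-\tw(X)|\ge c\rho_0^{-2}-CT^2-CT/\rho_0.$$
The Bers markings of $X$ and $X'$ have bounded length, so the left side is at most $d_\gamma(X,X')+C_\epsilon$. The lemma follows.
\end{proof}

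\begin{proof}[Proof of Theorem \ref{thm:examples}]
We divide the proof into four steps.

\head{The ray:} Let $X_k$ be the image under $F_k$ of the point given by Lemma \ref{lem:bottleneck} with $n=n_k$. A Dehn twist about $\gamma$ fixes $\cS(\gamma)$ pointwise, so $d(X_*,\psi_k^pX_*)\le Cp$ with $C$ independent of $N$. Hence $F_k^{-1}X_{k-1}$ and $F_k^{-1}X_{k+1}$ lie within $C(1+p_{k-1}+p_k)$ of the endpoints of $\zeta_{n_k}$. These endpoints are at distance at least $cn_k$ from $F_k^{-1}X_k$. By Proposition \ref{prop:lam}(1),
$$\angle_{X_k}(X_{k-1},X_{k+1})\ge\pi-C/\log N-C_N/\log k.$$
Fix $N$, and then $k_0$, so large that all these angles exceed $\pi-\vartheta/2$ and that $\arcsin(\delta/d(X_k,X_{k+1}))<\vartheta/4$. From now on constants may depend on $N$ and $k_0$.

We claim that $\angle_{X_k}(X_i,X_j)>\pi-\vartheta$ whenever $i<k<j$. By induction on $j-i$ and Lemma \ref{lem:angle}, the segments $[X_i,X_k]$ and $[X_k,X_j]$ pass within $\delta$ of $X_{k-1}$ and $X_{k+1}$ respectively. So the angle differs from $\angle_{X_k}(X_{k-1},X_{k+1})$ by less than $\vartheta/2$, which proves the claim.

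Thus $[X_{k_0},X_j]$ meets the compact $\delta$-ball about each intermediate $X_k$. A subsequence of these segments converges to a ray $r$ in $\Teich(S)$, and there are times $t_k$ with $d(r(t_k),X_k)\le\delta$. The claim also shows that the $t_k$ increase, and $c\log k\le t_{k+1}-t_k\le C\log k$. This proves part (1) of the theorem.

\head{The short curves:} Put $\gamma_k=F_k(\alpha_k)$. For $0\le j\le n_k$, associate to the \emph{model time} $t_k+j(t_{k+1}-t_k)/n_k$ the \emph{model point}
$$F_k\,\phi_k^j\,\psi_k^{\lfloor jp_k/n_k\rfloor}X_*.$$
These points are at bounded distance from equally spaced points of a geodesic in $\cS(\gamma_k)$, namely one in the product of the two axes. By convexity of the metric, there is $D'$ such that at each model time $r$ is within $D'$ of the model point.

For a curve $\gamma$ consider the interval $J_\gamma=\{t:d(r(t),\cS(\gamma))\le D'+1\}$. We enlarge $D'$ so that $[t_k,t_{k+1}]\subset J_{\gamma_k}$, and so that $t\in J_\gamma$ whenever $\gamma$ is a Bers curve of $r(t)$. Since $p_k\ge cn_k$, the model points move at a definite linear speed in the curve complexes of both $F_k(A_k)$ and $F_k(B_k)$. Every curve other than $\gamma_k$ has non-empty projection to one of these subsurfaces. So by (H1) there is $T_0$ such that
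$$|J_\gamma\cap[t_k,t_{k+1}]|\le T_0\quad\text{unless }\gamma=\gamma_k.$$
Note that $\gamma_k\ne\gamma_{k+1}$ and $t_{k+1}-t_k\to\infty$. We may ignore a compact initial part of the ray. Then $J_{\gamma_k}\subset[t_k-T_0,t_{k+1}+T_0]$, and $|J_\gamma|\le2T_0$ for every other curve.

Let $t^-<t^+$ be the model times nearest to $J_\gamma$ on either side of it. The segments from $r(t^\pm)$ to the model points stay at distance at least $1$ from $\cS(\gamma)$, so Lemma \ref{lem:modami}(1) applies to them. Pairs of consecutive model points fall into finitely many mapping class group orbits. Hence
\begin{equation}\label{eq:twbound}
d_\gamma(r(t^-),r(t^+))\le C(|J_\gamma|+1).
\end{equation}
By Lemma \ref{lem:modami}(2), the curves outside the sequence $\{\gamma_k\}$ have length bounded below along $r$.

The convex function $d(r(t),\cS(\gamma_k))$ is bounded above and below by positive constants at $t_k$ and $t_{k+1}$. Its slope after $t_{k+1}$ is therefore at least $-C/\log k$, so it is bounded below on $[t_{k+1},t_{k+1}+T_0]$. The same holds on $[t_k-T_0,t_k]$. Thus there is $\epsilon\in(0,1)$ such that $\ell_\gamma(t)\le\epsilon$ is possible only if $\gamma=\gamma_k$ and $t\in(t_k,t_{k+1})$ for some $k$.

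\head{The depth of the excursions:} Let $[X,X']$ be the part of $r$ on which $\ell_{\gamma_k}\le\epsilon$, if there is one. Its length is at most $C\log k$. Apply \eqref{eq:twbound} to $\gamma_k$, and apply Lemma \ref{lem:modami}(1) to unit pieces of the rest of $r([t^-,t^+])$. This gives $d_{\gamma_k}(X,X')\le C\log k$. By Lemma \ref{lem:depth}, $\ell_{\gamma_k}\ge c(\log k)^{-2}$. As $t_k\ge k$ for large $k$, this proves part (2).

\head{The ending lamination:} The ray is recurrent, so its ending lamination $\nu$ is minimal and filling. Let $\beta_k$ be a Bers curve of $r(t_k)$. Each $J_\gamma$ is bounded, so every accumulation point of the $\beta_k$ in $\mathcal{PML}(S)$ is an ending measure. The curves $F_k(a_k)$ and $F_k(a_{k+1})$ are joined to $\beta_k$ by paths of bounded length in $\mathcal C(S)$. A measured lamination that has zero intersection with a minimal filling one has the same support. Taking limits of the vertices of these paths, we see that all accumulation points of $F_k(a_k)$ and $F_k(a_{k+1})$ are supported on $\nu$. By Proposition \ref{prop:lam}(2), $\nu$ is not uniquely ergodic.
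\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}(2)]
We repeat the construction with annuli in place of the $A_k$. Choose distinct disjoint curves $\alpha_0,\alpha_1$, each of them non-separating or bounding a twice-punctured disk. Let $B_k$ be the component of $S\setminus\alpha_k$ that is not a pair of pants. Put $a_k=\alpha_k$, and choose $e_k\subset B_k$ so that $a_{k+1}$ and $e_k$ fill $B_k$. Use the multicurves $\{a_0,e_0\}$ and $\{a_1,e_1\}$, and set
$$\phi_k=\cD_{a_{k+1}}\cD_{e_k},\quad\psi_k=\cD_{a_k},\quad\cA_k=\{a_k\},\quad\cB_k=\{a_{k+1},e_k\}.$$

Now \eqref{eq:column} holds with $w_k=p_k\,i(a_k,e_{k+1})M_ka_k$. Let $p_k$ be least such that $|w_k|\ge k^{2\kappa}s_k$. The proof of Proposition \ref{prop:lam}(2) is unchanged. We have $s_{k+1}\le2|w_k|\le Ck^{2\kappa}s_k$ and $|M_{k+2}a_k|\ge|M_{k+1}e_{k+1}|\ge|w_k|$. Hence $s_k\le Ck^{2\kappa}|M_ka_k|$, and $p_k\le Ck^{4\kappa}$.

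Lemma \ref{lem:bottleneck} holds with the same proof, the factors $\cX_A$ and $\cX_{A'}$ being points. Since $d(X_*,\psi_k^pX_*)$ is bounded independently of $p$, the angles at the $X_k$ tend to $\pi$, and we obtain the ray $r$ as before. Every curve other than $\gamma_k$ has non-empty projection to $F_k(B_k)$, so the bounds on the intervals $J_\gamma$ persist.

Powers of a Dehn twist change annular coefficients by a bounded amount, except for the annulus about the twisting curve. So \eqref{eq:twbound} holds for curves outside the sequence $\{\gamma_k\}$, and for $\gamma_k$ it holds with right side $Ck^{4\kappa}$. Lemma \ref{lem:depth} now gives $\sys(r(t))\ge ct^{-4\kappa}$ for large $t$. The last step of the previous proof applies as it stands.
\end{proof}

\section{Unique ergodicity}\label{sec:ue}

Let $r$ be a WP ray, with harmonic Beltrami differentials $\mu_t$. We represent it by a smooth family of hyperbolic metrics $g_t$ on $S$ such that $\partial_tg_t$ is the traceless symmetric tensor determined by $\mu_t$; see \cite{Tro}. Then the logarithmic derivative of the $g_t$-length of a fixed tangent vector at $p$ is at most $C|\mu_t(p)|$ in absolute value.

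The \emph{core} of a hyperbolic surface is the complement of its standard cusp neighborhoods. It contains all simple closed geodesics. If $\sys\ge1/E$ with $E$ large, its diameter is at most $C\log E$.

\subsection{How long a curve can stay short}

\begin{lem}\label{lem:basic}
Suppose that $E$ is large and that $\sys\ge1/E$ on an interval $I$.
\begin{enumerate}
\item If $|I|\le E$ and $\ell_\gamma\le E^m$ on $I$, then $\int_I\sqrt{\ell_\gamma''/\ell_\gamma}\,dt\le C_m\log E$.
\item For $s,t\in I$ the metrics $g_s$ and $g_t$ are $E^{C(1+|s-t|)}$-bilipschitz.
\item At a time in $I$, a closed geodesic $\gamma$ that stays within distance $R$ of the core satisfies $\ell_\gamma''\ge c_RE^{-C}\ell_\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) With $f=\ell_\gamma$ we have
$$2\sqrt{f''/f}\le\frac{f''}{|f'|+E^{-2}}+\frac{|f'|+E^{-2}}f.$$
On each of the at most two intervals where $f$ is monotone, the right side has integral at most $\log(1+E^2\max|f'|)+\log(\max f/\min f)+1$. Finally $|f'|\le CE^{1/2}f$ by Lemma \ref{lem:pointwise}(3).

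(2) On an interval of length $c$, a curve that has length at most $1$ at some time has length at most $3/2$ at all times. By the collar lemma there are at most $\xi$ such curves. So by (1) and Lemma \ref{lem:pointwise}(3), the integral of $\|\mu_t\|_\infty$ over the interval is at most $C\log E$.

(3) The differential $\mu_t$ has norm one and is bounded in the cusps. So $|\mu_t|\ge c$ at some point within bounded distance of the core. Apply Lemma \ref{lem:pointwise}(1) with radius $R+C\log E$.
\end{proof}

The next proposition is the source of the exponent $2$.

\begin{prop}\label{prop:life}
Given $m$, let $E$ be sufficiently large. Suppose that on an interval $I$ we have $\Pi\ge1/E$, and $\ell_\gamma\le E^m$ for some curve $\gamma$. Then
$$|I|\le C_mE^{1/2}(\log E)^{2\xi-1}.$$
\end{prop}

\begin{proof}
The asserted bound is less than $E$, so it is enough to treat the case $|I|\le E$. We pass to smaller and smaller subintervals until a whole pants decomposition has bounded length.

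\head{The first curve:} There is $L_0$ such that every point of the core lies on a loop of length at most $L_0$ homotopic to a Bers curve. Put $L_1=2L_0$ and $u=u_{L_1}$. Let $\delta_0$ be a small constant. By Lemma \ref{lem:basic}(1) there is $I_1=[a,b]\subset I$ with $|I_1|\ge|I|/(C_m\log E)$ and $\int_{I_1}\sqrt{\ell_\gamma''/\ell_\gamma}\le\delta_0$.

Parametrize the $g_t$-geodesic representatives of $\gamma$ by a fixed circle, so that each point moves orthogonally to the geodesic. Let $v$ be its signed speed, and let $ds_t$ be the length element on the circle. Then $|\partial_t\log ds_t|\le Cu$. Differentiating the geodesic equation in $t$ gives $|v_{ss}-v|\le C|\nabla\mu_t|\le Cu$. The Green's function of $1-\partial_s^2$ on a circle is positive and has integral one, so $\int|v|\,ds_t\le C\int u\,ds_t$. Put $w=|v|+u$. By Lemma \ref{lem:pointwise}(1),
$$|\ell_\gamma'|+\int w\,ds_t\le C\ell_\gamma\sqrt{\ell_\gamma''/\ell_\gamma}.$$
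Hence $\ell_\gamma\le2\ell_\gamma(a)$ on $I_1$, and $\int_{I_1}\!\int w\,ds_t\,dt\le C\delta_0\ell_\gamma(a)$.

Let $\delta_1>0$, and suppose that $\int_{I_1}w\,dt\ge\delta_1$ at every point of the circle. At each point we have $ds_t\ge e^{-C\delta_1}ds_a$ until the time when $\int_a^tw$ reaches $\delta_1$. So the double integral is at least $\delta_1e^{-C\delta_1}\ell_\gamma(a)$. This is impossible if $\delta_0$ is small compared with $\delta_1$. Thus one of the moving points $p(t)$ satisfies $\int_{I_1}w\,dt<\delta_1$.

Take a loop of $g_a$-length at most $L_0$ through $p(a)$, homotopic to a curve $\alpha_1$. Let $l(t)$ be the sum of the $g_t$-lengths of this loop and of the path $p|_{[a,t]}$. As long as $l\le L_1$, both lie in the $L_1$-ball about $p(t)$, and so $l'\le Cw$. If $\delta_1$ is small, it follows that $\ell_{\alpha_1}\le L_1$ on $I_1$.

\head{The remaining curves:} Suppose that $j<\xi$ and that $\alpha_1,\dots,\alpha_j$ are distinct disjoint curves of length at most $L_j$ on an interval $I_j$. Since $\ell_{\alpha_j}$ is convex and at least $1/E$, we can cut $I_j$ into at most $C\log E$ intervals on each of which $\ell_{\alpha_j}$ varies by a factor of at most $2$. Take the longest, and let $l_j$ be the minimum of $\ell_{\alpha_j}$ on it. By Lemma \ref{lem:basic}(1), the integral of $\sqrt{\ell_{\alpha_j}''}/\ell_{\alpha_j}$ over it is at most $Cl_j^{-1/2}\log E$. So for a small constant $\delta_2$ it has a subinterval $I_{j+1}$ with
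\begin{equation}\label{eq:freeze}
|I_{j+1}|\ge\frac{c\,l_j^{1/2}|I_j|}{(\log E)^2},\qquad\int_{I_{j+1}}\frac{\sqrt{\ell_{\alpha_i}''}}{\ell_{\alpha_i}}\,dt\le\delta_2\quad(i\le j).
\end{equation}
For $i<j$ the second inequality is inherited from the earlier steps.

At the initial time of $I_{j+1}$, extend $\alpha_1,\dots,\alpha_j$ to a pants decomposition of bounded length. As $S$ is connected, some pair of pants has in its boundary both an old curve $\alpha_i$ and a new curve $\alpha_{j+1}$. Join the boundaries of their collars in this pair of pants by a shortest arc. This gives a connected graph $G$ containing loops homotopic to $\alpha_i$ and $\alpha_{j+1}$. Its length is at most $L_{j+1}/2$, where $L_{j+1}\ge L_j$ depends only on $L_j$.

As long as $G$ has length at most $L_{j+1}$, each of its points lies on a loop of length at most $3L_{j+1}$ homotopic to $\alpha_i$. By Lemma \ref{lem:pointwise}(2), the logarithmic derivative of the length of $G$ is then at most $C\sqrt{\ell_{\alpha_i}''}/\ell_{\alpha_i}$. The $L_j$ do not depend on $\delta_2$. So if $\delta_2$ is small, \eqref{eq:freeze} shows that $\ell_{\alpha_{j+1}}\le L_{j+1}$ on $I_{j+1}$.

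On $I_\xi$ the ray stays within bounded distance of the point $\cS(\alpha_1\cup\dots\cup\alpha_\xi)$, so $|I_\xi|\le C$. At any time in $I_\xi$ we have $\prod_{j<\xi}2l_j\ge\Pi\ge1/E$. Multiplying the estimates for the lengths of the intervals completes the proof.
\end{proof}

From now on we assume that $\Pi(r(t))\ge1/E(t)$ for large $t$, where either
$$E(t)=\frac{(\log t)^2}{(\log\log t)^{4\xi+1}}\qquad\text{or}\qquad E(t)=t^\theta.$$
The constant $\theta>0$ will be taken small compared with finitely many exponents that depend only on $S$. The meaning of ``large $t$'' may depend on the ray. Put
$$T(t)=E(t)^{1/2}(\log E(t))^{2\xi-1},\qquad K(t)=E(t)^{T(t)}.$$
For the first choice of $E$ we have $\log K(t)\le C\log t/\sqrt{\log\log t}$, so $K(t)=t^{o(1)}$.

By Proposition \ref{prop:life}, no curve has bounded length along $r$. So $r$ has an ending measure $\lambda$, and the length of each curve $\gamma$ attains its minimum at a unique time $t_\gamma$. Moreover, if $t$ is large and $\ell_\gamma(t)\le E(t)^m$, then $|t-t_\gamma|\le C_mT(t)$.

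\subsection{Overlaps and intersection numbers}

The \emph{overlap} of two geodesics in $\mathbb H^2$ is the length of the part of one that lies within distance $1$ of the other. It is symmetric, and differs by a bounded amount from the length of the orthogonal projection of one to the other. For distinct curves $\alpha,\beta$ on a hyperbolic surface, let $\ov(\alpha,\beta)$ be the largest overlap of a lift of $\alpha$ with a lift of $\beta$. On $r(t)$ we write $\ov_t$.

\begin{lem}\label{lem:overlap}
There are $m_0=m_0(S)$ and $t_0$ with the following property. Let $\alpha\ne\beta$ be curves, let $t_0\le a\le b-1$, and suppose that $\ell_\alpha'(a)\ge0\ge\ell_\beta'(b)$. Then for all $t\in[a,b]$,
$$\ov_t(\alpha,\beta)\le Q\,E(t)^{m_0},\qquad\text{where }Q=\max\{1,\ell_\alpha(a),\ell_\beta(b)\}.$$
\end{lem}

\begin{proof}
Fix a lift of each curve, and let $\ov(s)$ be their overlap at time $s$. Suppose that the maximum of $\ov/E^{m_0}$ on $[a,b]$ exceeds $Q$, and let it be attained at $t$. Write $E=E(t)$ and $h=1/E$. For $|s-t|\le h$ the metrics $g_s$ and $g_t$ are $2$-bilipschitz, by Lemma \ref{lem:pointwise}(3). So their geodesics uniformly fellow travel in the universal cover. In particular, if $[p,q]$ is a segment of one of the lifts that realizes $\ov(t)$, then $\ov(s)$ is within $C$ of the $g_s$-distance from $p$ to $q$.

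We claim that there are a sum $f$ of length functions of closed geodesics that stay within bounded distance of the core, and a choice of sign, such that
$$|\ov(s)-f(s)|\le CQE\ \text{ for }|s-t|\le h,\qquad t\pm h\in[a,b],\qquad\pm f'(t)\ge0.$$
If $t<a+h$, take $f=\lfloor\ov(t)/\ell_\alpha(t)\rfloor\ell_\alpha$ and the sign $+$. If $t>b-h$, use $\beta$ and the sign $-$.

In the remaining case both signs are allowed, and only the first condition matters. Partition the unit tangent bundle of the core of $r(t)$ into at most $CE$ sets of small fixed diameter, and consider the tangent vectors of $[p,q]$ at unit spacing. Starting at $p$, go to the last vector in the same set as the current one, take one more step, and repeat. This cuts $[p,q]$ into at most $CE$ segments, each of which has length at most $1$ or is almost closed. An almost closed segment fellow travels a closed geodesic. For $|s-t|\le h$, the $g_s$-length of the corresponding closed geodesic is within $C$ of the $g_s$-distance between the endpoints of the segment. The sum of these length functions proves the claim.

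By Lemma \ref{lem:basic}(3), $f(t\pm h)\ge(1+E^{-C})f(t)$. If $m_0$ is large compared with this $C$, the error $CQE$ is negligible, and $\ov(t\pm h)\ge(1+E^{-C}/2)\ov(t)$. Between $t$ and $t\pm h$ the function $E^{m_0}$ grows by a factor of at most $1+2m_0/t$, which is smaller. This contradicts the choice of $t$.
\end{proof}

The next lemma concerns a single hyperbolic surface. It produces fairly short curves with controlled intersection numbers.

\begin{lem}\label{lem:surgery}
Let $L$ be large, and let $X\in\Teich(S)$ satisfy $\sys(X)\ge1/L$.
\begin{enumerate}
\item Let $\sigma$ be a non-empty multicurve and $\omega\notin\sigma$ a curve, with $\ov(\alpha,\omega)\le L$ for all $\alpha\in\sigma$. Then either $\ell_\omega\le CL\,i(\sigma,\omega)$, or there is a curve $\gamma$ with $i(\gamma,\sigma)=0$, $\ell_\gamma\le CL$ and $i(\gamma,\omega)\le4\,i(\sigma,\omega)$.
\item Let $\omega_1\ne\omega_2$ be curves with $\ov(\omega_1,\omega_2)\le L$. For every curve $\beta$ there is a curve $\alpha$ with $\ell_\alpha\le L^6$ such that $i(\alpha,\omega_j)\le6\,i(\beta,\omega_j)$ for at least one $j$.
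\end{enumerate}
\end{lem}

\begin{proof}
Cut $X$ along a geodesic multicurve. Call an arc a \emph{bridge} if it is geodesic, orthogonal to the boundary at both ends, and of length at most a small constant $w_0$. The equidistant arc at distance $x$ from a bridge of length $l$ has length $l\cosh x$. For $l\le w\le w_0$, the \emph{$w$-strip} of the bridge is the union of the equidistant arcs of length at most $w$. By the collar lemma in the double, there are at most $C$ bridges, and their $w_0$-strips are disjoint embedded rectangles. Outside these strips the boundary has an embedded normal neighborhood of definite width, so by area it has bounded length. Consequently, for $w\le w_0$,
\begin{equation}\label{eq:strips}
\text{the boundary outside the $w$-strips has length at most }C\log(1/w).
\end{equation}

(1) Cut along $\sigma$ and take $w=e^{-2L}$. Let $G$ be the union of $\sigma$ and the bridges of length at most $w$. Consider an arc of $\omega\setminus\sigma$ that meets a $w$-strip. For a distance $L$ from the meeting point it cannot leave the $w_0$-strip, and so it stays within distance $1$ of one lift of $\sigma$. By the overlap bound, it has length at most $L$, and it crosses a bridge at most once. So $\omega$ meets $G$ in at most $2\,i(\sigma,\omega)$ points.

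Let the \emph{pieces} be the components of the cut surface with the $w$-strips removed. By \eqref{eq:strips} their boundaries have length at most $CL$. These boundaries are isotopic to those of a regular neighborhood of $G$. If one of them is a curve, it is the required $\gamma$.

Otherwise every piece is a disk or a once-punctured disk, because every component of $G$ contains a curve. An arc of $\omega\setminus\sigma$ that misses the $w$-strips is then a simple geodesic arc in a piece. It is homotopic relative to its endpoints to a subarc of the boundary, so its length is at most $CL$. Also $\omega$ itself cannot lie in a piece. Hence $\ell_\omega\le CL\,i(\sigma,\omega)$.

(2) We may assume that $\ell_\beta>L^6$. Take a subarc of $\beta$ of length $L^5$, and mark points on it at spacing $2$. We can cover $\beta$ by $CL^2$ balls of radius $\varepsilon=1/(100L)$ centered on $\beta$. One of them contains $cL^3$ marked points. Let $I$ be the geodesic arc of length $4\varepsilon$ orthogonal to $\beta$ with the same center. The strands of $\beta$ through these marked points cross $I$ almost orthogonally.

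Call the arcs between consecutive points of $\beta\cap I$ \emph{gaps}. Next to a gap of length at least $w$, the surface cut along $\beta$ has a boundary arc of length $\varepsilon$ outside the $(w/10)$-strips. Different gaps give disjoint arcs. By \eqref{eq:strips}, at most $CL\log(1/w)$ gaps have length at least $w$. So at most $CL^2$ gaps are longer than $e^{-4L}$. Summing over dyadic scales, the other gaps have total length at most $e^{-3L}$.

It follows that two of our $cL^3$ strands cross $I$ in the same direction at the ends of an arc $I_0\subset I$ of length at most $e^{-3L}$. Let $G$ be the graph formed by $I_0$ and the part of the subarc between these two crossings. Its length is at most $L^5+2$. It carries an almost geodesic loop, and hence a hyperbolic element of $\pi_1(S)$.

Lift $I_0$ to $\mathbb H^2$. The two lifts of $\beta$ through its endpoints stay $e^{-L}$-close for a distance $L+1$ on each side. For at least one $j$, every lift of $\omega_j$ that meets $I_0$ crosses one of them within distance $L$. Indeed, otherwise lifts of $\omega_1$ and $\omega_2$ would both run between them, and would have overlap greater than $L$. For this $j$, the curve $\omega_j$ meets $I_0$ at most $2\,i(\beta,\omega_j)$ times, and $G$ at most $3\,i(\beta,\omega_j)$ times.

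It remains to find a curve $\alpha$ that runs over each edge of $G$ at most twice. Choose a maximal tree in $G$. If one of the resulting embedded cycles is a curve, take it. If not, two of the cycles represent parabolic elements that do not commute. Peripheral loops separate, so a neighborhood of the tree and these two edges is a pair of pants. Its third boundary component is the required curve.
\end{proof}

Fix a Bers curve $\eta$ at a time so large that $t_\eta\ge t_0$.

\begin{prop}\label{prop:bind}
For all large $t$ and every curve $\beta$,
$$\frac{i(\beta,\lambda)}{\ell_\lambda(t)}+\frac{i(\beta,\eta)}{\ell_\eta(t)}\ge K(t)^{-C}.$$
\end{prop}

\begin{proof}
By continuity it is enough to prove this with $\lambda$ replaced by any Bers curve $\omega$ with $t_\omega\ge2t$. Write $E=E(2t)$. By Lemma \ref{lem:overlap}, $\ov_t(\eta,\omega)\le E^{m_0+1}$. Put $m_1=6(m_0+1)$. By Lemma \ref{lem:surgery}(2), it is enough to show that every curve $\alpha$ with $\ell_\alpha(t)\le E^{m_1}$ satisfies
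\begin{equation}\label{eq:key}
\ell_\omega(t)\le K(t)^Ci(\alpha,\omega)\qquad\text{and}\qquad\ell_\eta(t)\le K(t)^Ci(\alpha,\eta).
\end{equation}

Put $m_{j+1}=m_j+m_0+1$. By Proposition \ref{prop:life} there is $\tau\le CT(t)$ such that no curve has length at most $E^{m_{\xi+1}}$ throughout a subinterval of $[t/2,2t]$ of length $\tau$. Let $s_j=t+(j-1)\tau$.

Suppose that $\sigma_j$ is a multicurve with $j$ components, each of length at most $E^{m_j}$ at one of the times $s_1,\dots,s_j$, and that $i(\sigma_j,\omega)\le5^{j-1}i(\alpha,\omega)$. For $j=1$ we take $\sigma_1=\alpha$. At time $s_{j+1}$ every component has passed its minimum and is longer than $E^{m_{\xi+1}}$. By Lemma \ref{lem:overlap}, its overlap with $\omega$ at that time is at most $L=E^{m_j+m_0}$. Apply Lemma \ref{lem:surgery}(1) on $r(s_{j+1})$.

In the second alternative we obtain a curve $\gamma$ of length at most $E^{m_{j+1}}$. It is too short to be a component of $\sigma_j$, so we can continue with $\sigma_{j+1}=\sigma_j\cup\gamma$. This cannot happen when $j=\xi$. So for some $j\le\xi$ the first alternative holds, and $\ell_\omega(s_{j+1})\le E^Ci(\alpha,\omega)$. Lemma \ref{lem:basic}(2) now gives the first inequality in \eqref{eq:key}. The second is proved in the same way, with $s_j=t-(j-1)\tau$.
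\end{proof}

\subsection{The Teichm\"uller ray}

By Lemma \ref{lem:basic}(3), $\ell_\eta(t)\ge\exp(t^{1/2})$ for large $t$, which is much greater than $K(t)^C$. So Proposition \ref{prop:bind} shows that $i(\beta,\lambda)>0$ for every curve $\beta$. Hence the support of $\lambda$ is minimal and filling, and is the whole ending lamination.

Let $\lambda'$ be any transverse measure on this support. Scale $\lambda$ and $\lambda'$ so that $\bar\lambda=\lambda+\lambda'$ satisfies $i(\bar\lambda,\eta)=1$. Let $q_s$ be the flat surface of area one with vertical foliation $e^s\bar\lambda$ and horizontal foliation $e^{-s}\eta$. Let $\Sigma$ be its set of zeros and punctures, and let $|\beta|_s$ denote flat length. The density $f=d\lambda/d\bar\lambda$ is a bounded function that is constant on vertical leaves. To prove unique ergodicity we must show that $f$ is constant.

Given a large $s$, choose $t\le s^2$ with $\ell_\eta(t)=e^s$. Two geodesic arcs of length $c/E(t)$ in the core of $r(t)$ cross at most once, so $i(\lambda,\eta)\le CE(t)^2\ell_\lambda(t)\ell_\eta(t)$. Proposition \ref{prop:bind} therefore gives, for all large $s$ and every curve $\beta$,
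\begin{equation}\label{eq:flatsys}
|\beta|_s\ge\max\{e^si(\beta,\lambda),\,e^{-s}i(\beta,\eta)\}\ge K(s^2)^{-C}.
\end{equation}
For Theorem \ref{thm:criterion} one could now appeal to the criterion of Trevi\~no and Smith. We prove a simple variant that also covers Theorem \ref{thm:low}.

For a large number $R$ put $\rho=R^{-1/20}$. Call $s\in[R,2R]$ \emph{good} if the set of centers of embedded Euclidean disks of radius $\rho$ in $q_s\setminus\Sigma$ has a component of area at least $1-\rho$.

\begin{lem}\label{lem:flat}
If for all large $R$ the good times have measure at least $R^{1/2}$, then $f$ is almost everywhere constant.
\end{lem}

\begin{proof}
Fix a smooth even bump function $\chi$ of integral one supported in $[-\frac1{10},\frac1{10}]$. Let $f_s$ be the convolution of $f$ with $\rho^{-1}\chi(x/\rho)$ along the horizontal leaves of $q_s$. Let $\varsigma$ be the spectral measure of $f$ for the horizontal flow on the orientation cover of $q_0$. With $h=\rho e^{-s}$, and with the derivative taken in $q_s$,
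$$\rho^2\|\partial_xf_s\|_2^2=\int|hy\,\hat\chi(hy)|^2\,d\varsigma(y).$$
The integral of the right side over all $s\in\mathbb R$ is at most $C\|f\|_2^2$. So there is a good $s$ with $\|\partial_xf_s\|_2\le C\rho^{-1}R^{-1/4}$. Also $\|f_s-f\|_2\to0$ as $R\to\infty$.

Take a maximal $\rho/20$-separated subset of the large component. It has at most $C\rho^{-2}$ points. The disks of radius $\rho/5$ about them cover the component with bounded multiplicity, and any two are linked by a chain in which consecutive centers are within $\rho/10$. On each disk $f_s$ depends only on $x$. Apply the Poincar\'e inequality on these disks. It shows that on the component $f_s$ is within $C\rho^{-2}\|\partial_xf_s\|_2\le CR^{-1/10}$ of a constant in $L^2$. Now let $R\to\infty$.
\end{proof}

We use two elementary facts. First, the $x$-neighborhood of $\Sigma$ has area at most $Cx^2$ and boundary of length at most $Cx$. After a slight increase of $x$, its boundary is a union of disjoint circles. Second, a point at distance more than $2\rho$ from $\Sigma$ either is the center of an embedded $\rho$-disk, or lies on a closed regular geodesic of length at most $2\rho$.

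\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Here $K(t)=t^{o(1)}$. By \eqref{eq:flatsys}, for $s\in[R,2R]$ every curve has flat length at least $R^{-o(1)}$, which is much greater than $\rho$. So every point outside the $2\rho$-neighborhood $V$ of $\Sigma$ is the center of an embedded $\rho$-disk. Moreover every component of $\partial V$ bounds a disk or a once-punctured disk. By the isoperimetric inequality these disks have total area at most $C\rho^2$. The complement of their union is connected, misses $\partial V$, and is too large to lie in $V$. So every $s\in[R,2R]$ is good, and Lemma \ref{lem:flat} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}(1)]
Take $E(t)=t^\theta$ and $\theta_1=\theta/\xi$. Let $R$ be large. We verify the hypothesis of Lemma \ref{lem:flat} in three steps.

\head{Twisting:} Let $\gamma$ be a curve with $|\gamma|_s\le1$ for some $s\in[R,2R]$. It crosses $\eta$, by Proposition \ref{prop:bind} at a fixed time. We claim that $d_\gamma(\lambda,\eta)\le M$, where $M=\rho^{-1/10}$.

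We have $|\gamma|_0\le e^{2R}$, and so $\ell_\gamma(0)\le e^{3R}$. If $t_\gamma$ is large, Lemma \ref{lem:basic}(3) gives $\ell_\gamma(0)\ge\exp(t_\gamma^{1/2})$. Thus $t=\max\{t_\gamma,t_\eta+1\}$ is at most $R^3$. For Bers curves $\omega$ converging to $\lambda$, Lemma \ref{lem:overlap} gives $\ov_t(\gamma,\omega)\le E(R^3)^C\ell_\gamma(t)$. The same bound holds for $\ov_t(\gamma,\eta)$. If $t=t_\gamma$, this is again Lemma \ref{lem:overlap}. Otherwise $r(t)$ is a fixed surface, on which the overlap of two curves is at most the sum of their lengths plus a constant. So the twists of $\omega$ and $\eta$ about $\gamma$ on $r(t)$ are at most $E(R^3)^C$. Passing to the limit proves the claim, if $\theta$ is small.

\head{Area:} Call a connected subsurface $W$ of $q_s$ \emph{elementary} if no two curves contained in $W$ intersect essentially. We claim that if $W$ is elementary and $\partial W$ has length $l\le1$, then
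\begin{equation}\label{eq:area}
\area(W)\le CMl^2.
\end{equation}
After adding disks and once-punctured disks bounded by components of $\partial W$, we may assume that $W$ is a disk, a once-punctured disk, an essential annulus or an essential pair of pants. The regular vertical leaves are dense, and the regular horizontal leaves are isotopic to $\eta$, which has flat length $e^s$. So both meet $W$ in arcs. Each of the two families of arcs has transverse measure at most $l$. The area of $W$ is the integral, over pairs of a vertical and a horizontal arc, of their number of crossings. Two such arcs are simple and form no bigon. In a surface of this type, all but a bounded number of their crossings therefore come from relative spiralling about essential boundary components. By the first step this contributes at most $CM$ crossings, which proves \eqref{eq:area}.

\head{Good times:} By \eqref{eq:area}, a flat cylinder of circumference at most $2\rho$ has height at most $CM\rho$. So every point outside the $CM\rho$-neighborhood $V$ of $\Sigma$ is the center of an embedded $\rho$-disk. The set $V$ and the elementary components of its complement have total area at most $CM^3\rho^2\le\rho$. Hence, if $s$ is not good, two components are not elementary. This is impossible when $\xi=2$. When $\xi=3$, it forces a component $\gamma$ of $\partial V$ to cut $S$ into two subsurfaces of complexity one. Call such a curve \emph{central}. We have $|\gamma|_s\le CM\rho$.

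For a central curve $\gamma$, consider the interval $I_\gamma=\{s\in[R,2R]:|\gamma|_s<\rho^{1/2}\}$. Two distinct central curves intersect, and every component of the complement of their union is elementary. If both were shorter than $\rho^{1/2}$, then \eqref{eq:area} would bound the total area by $CM\rho<1$. So the intervals $I_\gamma$ are pairwise disjoint.

At the midpoint of $I_\gamma$ the flat length of $\gamma$ is at most $2e^{-|I_\gamma|/2}$. So \eqref{eq:flatsys} gives $|I_\gamma|\le R^{1/4}$, if $\theta$ is small. Suppose that $s\le2R-R^{1/4}-1$ is not good, and let $\gamma$ be as above. Flat lengths change by a factor of at most $e$ in unit time. So the last unit subinterval of $I_\gamma$ lies after $s$, and on it $\gamma$ has length at least $\rho^{1/2}/e>CM\rho$. By disjointness, all times in this subinterval are good. Thus every subinterval of $[R,2R]$ of length $R^{1/4}+2$ contains a unit interval of good times, and Lemma \ref{lem:flat} applies.
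\end{proof}

\end{document}
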